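\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Mtil}{\widetilde{M}}
\newcommand{\gtil}{\widetilde{g}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\es}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Id}{Id}
\numberwithin{equation}{section}

\title[Sharp volume comparison for balls]{Sharp volume comparison for balls of small radius in the universal cover of hyperbolic manifolds}
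\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Guth's sharp conjecture on the volume of balls, in every dimension $n\geq4$, for all radii up to an absolute constant. Namely, let $g$ be a metric on a closed hyperbolic $n$-manifold whose volume is less than the hyperbolic volume. Then for every $R\leq 1/50$, some $R$-ball in the universal cover of $g$ is strictly larger than an $R$-ball in $\HH^n$. The main tool is a sharp isoperimetric inequality for the Monge--Amp\`ere operator on hyperbolic space.
\end{abstract}

\maketitle

\section{Introduction}

For a closed Riemannian manifold $(M,g)$ with universal cover $(\Mtil,\gtil)$, put
$$V_{(\Mtil,\gtil)}(R):=\sup_{x\in\Mtil}\vol B_{\gtil}(x,R).$$
As $R\to\infty$ this function detects the volume entropy of $g$, and as $R\to0$ it detects the minimum of its scalar curvature. Guth proposed the following comparison at all scales.

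\begin{conjecture}[{\cite[Conjecture 2]{Gu}}]\label{conj}
Let $(M^n,hyp)$ be a closed hyperbolic manifold. If $\vol(M,g)<\vol(M,hyp)$, then $V_{(\Mtil,\gtil)}(R)>V_{\HH^n}(R)$ for every $R>0$.
\end{conjecture}

Two kinds of results support it. The first keeps the sharp hypothesis but gives no control on the radius. It is due to Besson, Courtois and Gallot, and to Katok for surfaces.

\begin{theorem}[\cite{BCG}, \cite{Kt}]
The conclusion of Conjecture \ref{conj} holds for all $R$ beyond a threshold which depends on $g$.
\end{theorem}

The second controls the radius but loses a constant in the hypothesis. Guth \cite{Gu} treated $R=1$ in this way and asked for one constant serving all $R\geq1$. Karam \cite{Ka} found such a constant for surfaces. After partial results in higher dimensions \cite{BK,Sa,Al}, Zhang settled the question.

\begin{theorem}[\cite{Gu}, \cite{Ka}, \cite{Zh}]
There is $\delta(n)>0$ such that $\vol(M,g)<\delta(n)\vol(M,hyp)$ implies $V_{(\Mtil,\gtil)}(R)\geq V_{\HH^n}(R)$ for all $R\geq 1$.
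\end{theorem}

Chodosh and Vikman \cite{CV} recently proved Conjecture \ref{conj} for surfaces, by an argument resting on uniformization. Karam and Sabourau \cite{KS} proved its analog for graphs. In higher dimensions, these works give no radius independent of $g$ at which the conjecture holds. We obtain an interval of such radii, which does not even depend on the dimension.

\begin{maintheorem}\label{main1}
Let $(M,hyp)$ be a closed hyperbolic manifold of dimension $n\geq4$, and let $g$ be a metric on $M$ with $\vol(M,g)<\vol(M,hyp)$. Then for every $R\in(0,\frac1{50}]$,
$$V_{(\Mtil,\gtil)}(R)>V_{\HH^n}(R).$$
\end{maintheorem}

This is a special case of the following statement.

\begin{maintheorem}\label{main2}
Let $(M,g)$ and $N$ be closed connected oriented Riemannian manifolds of dimension $n\geq4$, with $N$ hyperbolic. Suppose that there is a map $M\to N$ of nonzero degree and that $\vol(M,g)<\vol(N)$. Then $V_{(\Mtil,\gtil)}(R)>V_{\HH^n}(R)$ for every $R\in(0,\frac1{50}]$.
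\end{maintheorem}

The limit $R\to0$ gives Schoen's conjecture \cite{Sc} in these dimensions: if $g$ has scalar curvature at least $-n(n-1)$, then $\vol(M,g)\geq\vol(N)$. Indeed, a slight dilation of a counterexample would still have volume less than $\vol(N)$, while all its small balls would be smaller than hyperbolic ones. An inequality of this kind with a dimensional constant is proved in \cite{OA}. We do not prove Conjecture \ref{conj} in full: radii larger than $1/50$ and the dimension $n=3$ are not treated here.

The main tool concerns convex functions on $\HH^n$. For such a function write
$$\D\psi:=n(\det\Hess\psi)^{1/n}.$$
Let $I(v)$ be the boundary area of a ball of volume $v$ in $\HH^n$.

\begin{maintheorem}\label{main3}
Let $n\geq4$ and let $E\subset\HH^n$ be a compact set of volume $v\leq V_{\HH^n}(2/5)$. For every $\eps>0$ there is a smooth convex $1$-Lipschitz function $\psi$ on $\HH^n$ such that
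$$\int_E\D\psi\geq I(v)-\eps.$$
\end{maintheorem}

Since $\D\psi\leq\Delta\psi$, this strengthens the isoperimetric inequality for these sets, and it is sharp for balls. It is essential for us that the diameter of $E$ is unrestricted. The Euclidean counterpart, where $\nabla\psi$ maps $E$ onto the unit ball, underlies the transport and Alexandrov--Bakelman--Pucci proofs of the isoperimetric inequality (see \cite{Ca}) and Serre's compensated integrability \cite{Se}. In $\HH^n$, the sign of a curvature term in the Monge--Amp\`ere mass was used in \cite{ABP} to obtain the Euclidean constant. Theorem \ref{main3} requires a sharp estimate of that term. For related inequalities on convex bodies, see \cite{WZ}.

\medskip

Here is the idea of the proof of Theorem \ref{main2}. Suppose that no $R$-ball is larger than the hyperbolic one. Smaller balls may still be too large, so we replace them by sets $\{y:\dist(x,y)<q(x,t)+q(y,t)\}$, where $q$ solves an ordinary differential equation in $t$. On average, these sets have no more boundary per unit volume than hyperbolic balls. We then build a barycenter map to $\HH^n$ as in \cite{BCG}. The Busemann functions are replaced by the functions that Theorem \ref{main3} attaches to the images of our sets under the map itself, so the map arises as a fixed point. Finally we integrate against a weight made from its Jacobian, which plays the role of the conformal factor in \cite{CV}. This gives $\vol(N)\leq\vol(M,g)$.

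\medskip

Section \ref{secprel} collects facts on hyperbolic balls and convex functions. In Section \ref{secGB} we prove a Gauss--Bonnet inequality, and in Section \ref{seccal} we turn it into a sharp integral inequality for convex functions. Theorem \ref{main3} is proved in Section \ref{secpot}. The sets replacing balls are constructed in Section \ref{secsets}. Theorems \ref{main1} and \ref{main2} are proved in Section \ref{secproof}.

\section{Preliminaries}\label{secprel}

Throughout, $n\geq4$, $m=n-1$, and $\omega$ is the volume of the Euclidean unit $n$-ball. We write
$$V(t)=V_{\HH^n}(t),\qquad S(t)=V'(t)=n\omega\sinh^mt,\qquad h=S/V.$$
Thus $I(V(t))=S(t)$ and $I'(V(t))=m\coth t$, so $I$ is concave. Let $\sigma(v)=(v/\omega)^{1/n}$ and $\sigma_t=\sigma(V(t))$. From $\max(t^n,\sinh^nt/\cosh t)\leq V(t)/\omega\leq\sinh^nt$ we get
\begin{equation}\label{sigma}
t\leq\sigma_t\leq\sinh t,\qquad \frac n{\sigma(v)}\leq\frac{I(v)}v\leq\frac{n\cosh\sigma(v)}{\sigma(v)}.
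\end{equation}
Define
$$\gamma(t)=(1/h)'=1-\frac{m\coth t}{h(t)},\qquad \tau(t)=1-n\gamma(t).$$

\begin{lemma}\label{profile}
The function $\tau$ is increasing and $0<\tau(t)\leq\tanh^2t$. Equivalently, $\gamma$ is decreasing and $1/(n\cosh^2t)\leq\gamma(t)<1/n$. For all $v\geq0$ and $t>0$,
$$I(v)\geq I_t(v):=h(t)\big[(1-\tau(t))V(t)^{1/n}v^{m/n}+\tau(t)v\big].$$
\end{lemma}

\begin{proof}
The function $\frac1mS(t)\tanh t\,\big(1-\frac1{n\cosh^2t}\big)$ has derivative $S(t)\big(1+\frac{3\tanh^2t}{mn\cosh^2t}\big)$, so it is at least $V(t)$. This is the lower bound on $\gamma$. In particular $h$ decreases.

Put $y=\coth t-h/n$, so that $\tau h=nmy$. Then $y'=1-(n+1)y\coth t+ny^2$, $y(0)=0$ and $y'(0)=1/(n+2)$. At a first zero of $y'$ we would have $y''=(n+1)y/\sinh^2t>0$, which is absurd. So $\tau h$ and $\tau$ are positive and increasing.

The derivative of $I(v)/v^{m/n}$ with respect to $v^{1/n}$ at $v=V(t)$ is $\tau h$. Hence $I(v)/v^{m/n}$ is a convex function of $v^{1/n}$. The last assertion says that it lies above its tangent lines.
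\end{proof}

The distance of $\HH^n$ is jointly convex, so infimal convolutions of convex functions with $\dist$ or $\dist^2$ are convex. A convex function $\psi$ has a second order Taylor expansion almost everywhere, and this defines $\Hess\psi$ and $\D\psi$. To \emph{mollify} $\psi$ is to average it over isometries close to the identity, with a smooth weight. This preserves convexity and Lipschitz bounds. The function $\det^{1/n}$ is concave and increasing on nonnegative symmetric matrices. Hence $\D$ of the mollification of $\psi$ is at least the mollification of $\D\psi$.

We write $\es_k$ for the $k$th elementary symmetric function. The G\aa rding cone $\Gamma_k$ is the component of $\{\es_k>0\}$ containing the positive vectors. It is convex, it is stable under adding nonnegative vectors, and $\es_1>0$ on it. Symmetric functions and symmetric sets are extended to symmetric matrices through eigenvalues, and these properties persist.

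\section{A Gauss--Bonnet inequality}\label{secGB}

In this section $d=2k\geq4$ and $\bar\es_k=\es_k/\binom dk$. For a positive function $u$ on the round sphere $\Sph^d$, put
$$X_u=2u\Hess u+(u^2-|\nabla u|^2)\Id.$$
This is twice the Schouten endomorphism of the metric $u^{-2}g_{\Sph^d}$. For smooth $u$, the Chern--Gauss--Bonnet formula reads (see \cite{Vi})
\begin{equation}\label{CGB}
\int_{\Sph^d}\bar\es_k(X_u)\,u^{-d}=\vol(\Sph^d).
\end{equation}
By approximation it also holds for $u\in C^{1,1}$.

\begin{lemma}\label{envelope}
For every smooth $u>0$, we have $\int_{\{X_u\in\Gamma_k\}}\bar\es_k(X_u)\,u^{-d}\geq\vol(\Sph^d)$.
\end{lemma}

\begin{proof}
We use an envelope, as in Berman's treatment of holomorphic Morse inequalities \cite{Be}. Its regularity comes from the symmetry argument of Bedford and Taylor \cite{BT}; compare \cite{ABP}.

Call a smooth $v>0$ admissible if $X_v\in\Gamma_k$. The expression
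$$X_v/v=2\Hess v+(v-|\nabla v|^2/v)\Id$$
is concave and homogeneous in the $2$-jet of $v$, and increasing in the value of $v$. So the admissible functions form a convex cone which contains the positive constants and is stable under rotations and regularized maxima. Let $w$ be the supremum of all admissible $v<u$.

Let $T$ be a rotation at distance $\eps$ from the identity. If $v_1,v_2<u$ are admissible, then $\frac12(v_1\circ T+v_2\circ T^{-1})$ is admissible and less than $(1+C\eps^2)u$. Hence $w\circ T+w\circ T^{-1}\leq2(1+C\eps^2)w$, and $w$ is semiconcave. By Dini's theorem, $w$ is a uniform limit of admissible functions. These satisfy $\Delta v\geq-kv$. Therefore $w\in C^{1,1}$, and $X_w\in\overline{\Gamma}_k$ almost everywhere.

Suppose that $w<u$ and $X_w\in\Gamma_k$ at a point where $w$ is twice differentiable. Subtract a small positive quadratic form from the Taylor polynomial of $w$ and add a much smaller positive constant. The regularized maximum of this local function and an admissible function close to $w$ contradicts the definition of $w$. So $\es_k(X_w)=0$ almost everywhere on $\{w<u\}$. On $\{w=u\}$ we have $X_w=X_u$ almost everywhere. Now apply \eqref{CGB} to $w$.
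\end{proof}

For $r\in[0,\infty)^d$ put $x_i=(1-r_i)/(1+r_i)$ and
$$P(r)=\bar\es_k(x)\prod_i(1+r_i)=\binom dk^{-1}\sum_{|J|=k}\ \prod_{i\in J}(1-r_i)\prod_{i\notin J}(1+r_i).$$
Let $\U=\{r:x\in\Gamma_k\}$ and $P_+=P\cdot 1_{\U}$. The next statement transfers Lemma \ref{envelope} to hyperbolic space through envelopes of horospheres, a construction of Epstein (see \cite{EGM}).

\begin{proposition}\label{GB}
Let $\Sigma$ be a closed $d$-manifold, $z:\Sigma\to\HH^{d+1}$ a smooth map, and $\nu$ a unit vector field along $z$ such that $\langle\nu,dz\rangle$ is exact. Suppose that the covariant derivative $D\nu:T\Sigma\to\nu^\perp$ is invertible, and that $A=(dz)^\perp(D\nu)^{-1}$ is symmetric and nonnegative. Then
$$\int_\Sigma P_+(A)\,|\det D\nu|\geq\vol(\Sph^d).$$
Equality holds if $\Sigma$ is connected and $A<\Id$.
\end{proposition}

\begin{proof}
Use the hyperboloid model and write $\langle\nu,dz\rangle=d\phi$. The null vectors $Y=e^{-\phi}(z+\nu)$ and $Y'=e^{\phi}(z-\nu)$ satisfy
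$$dY=e^{-\phi}(\Id+A)D\nu,\qquad dY'=-e^{\phi}(\Id-A)D\nu.$$
Write $Y=(1,\xi)/u$. Since $|dY|^2=u^{-2}|d\xi|^2$, the map $\xi$ is a diffeomorphism from each component of $\Sigma$ onto $\Sph^d$. We use it as a coordinate. The vector $Y'$ is null and orthogonal to $dY$, and $\langle Y,Y'\rangle=-2$. These conditions force
$$Y'=\frac{|\nabla u|^2}u(1,\xi)+u(1,-\xi)-2(0,\nabla u).$$
Comparing components tangent to $\Sph^d$ gives $dY'=-dY\circ X_u$. So if $A$ has eigenvalues $r_i$, then $X_u$ has eigenvalues $e^{2\phi}x_i$. The volume element $u^{-d}\,d\xi$ equals $e^{-2k\phi}\prod(1+r_i)|\det D\nu|$. The factors $e^{\phi}$ cancel, and the claims follow from Lemma \ref{envelope} and \eqref{CGB}.
\end{proof}

\begin{lemma}\label{algebra}
Let $A$ be a positive definite symmetric $d\times d$ matrix.
\begin{enumerate}
\item If $\bar r^{\,d}=\det A$, then $P_+(A)\leq(1-\bar r^2)_+^k$.
\item If $\nu$ is a unit vector, $r_0=\langle A\nu,\nu\rangle$ and $r_0\bar r^{\,d-1}=\det A$, then $P_+(A)\leq(1-\bar r^2)_+^{k-1}(1-r_0\bar r)_+$.
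\end{enumerate}
\end{lemma}

\begin{proof}
The set $\U$ is stable under decreasing coordinates. A path which starts in $\U$ and along which $P>0$ stays in $\U$.

We claim that $\partial_iP\leq0$ on $\U$. As $P$ is affine in $r_i$, the number $\partial_iP$ is a positive multiple of the value of $\es_k$ at $x$ with $x_i$ replaced by $-1$. If it were positive, that point would lie in $\Gamma_k$, and so would $(-1,1,\dots,1)$. But $\es_k(-1,1,\dots,1)=\binom{2k-1}k-\binom{2k-1}{k-1}=0$.

As a function of two coordinates, $P=c_0+c_1(r_i+r_j)+c_2r_ir_j$. On $\U$ we have $c_1\leq0$, by the claim at $r_j=0$. So bringing $r_i$ and $r_j$ closer with fixed product does not decrease $P$, and we stay in $\U$. In finitely many steps, any group of coordinates can thus be replaced by its geometric mean. Since
$$P(r_0,\bar r,\dots,\bar r)=(1-\bar r^2)^{k-1}(1-r_0\bar r),$$
and a point of $\U$ has at least $k\geq2$ coordinates less than $1$, we get (1). We also get (2) when $\nu$ is an eigenvector.

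In general, suppose $A\in\U$ and write $A=A_0+w\otimes w$ with $w=A\nu/\sqrt{r_0}$. Then $A_0\nu=0$ and $0\leq A_0\leq A$, so $A_0\in\U$. The function $P$ is affine along rank one directions. In an eigenbasis of $A_0$ containing $\nu$,
$$P(A)=P(A_0)+\sum w_i^2\,\partial_iP(A_0)\leq P(A_0+r_0\,\nu\otimes\nu).$$
So $A_0+r_0\,\nu\otimes\nu$ lies in $\U$. It has the same determinant as $A$, and the previous case applies.
\end{proof}

\section{An integral inequality for convex functions}\label{seccal}

\begin{definition}
A function $\psi$ on $\HH^n$ is \emph{regular} if it is smooth and proper, its Hessian is positive definite, and $\{|\nabla\psi|\leq1\}$ is compact.
\end{definition}

Put $p=|\nabla\psi|$, $\nu=\nabla\psi/p$ and $H=\Hess\psi$, and let $H_\perp$ be the restriction of $H$ to $\nu^\perp$. Define $\kappa$ and $\lambda$ by
$$\det H_\perp=(p\kappa)^m,\qquad \det H=\lambda(p\kappa)^m.$$
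Thus $\kappa$ is the geometric mean of the principal curvatures of the level sets, and $1/\lambda=\langle H^{-1}\nu,\nu\rangle$. In this section, integrals over $\HH^n$ are taken on $\{0<p<1\}$.

Fix $r\in(0,\frac12]$. The \emph{model} is the function $\cosh\dist(o,\cdot)/\sinh r$. For the model, $\{p<1\}$ is the ball $B(o,r)$, and
$$H=e\Id,\quad\lambda=e,\quad\kappa=e/p,\qquad\text{where } e=e_r(p):=(p^2+\sinh^{-2}r)^{1/2}.$$
Note that $e^2>3$ and $e(1)=\coth r$.

Let $\ell=\lfloor m/2\rfloor$. For $p\leq s\leq1$ put
$$F_s=\Big(1-\frac{s^2}{p^2\kappa^2}\Big)_+^{\ell}\Big(1-\frac{s^2-p^2}{\lambda p\kappa}\Big)_+.$$
Given a function $w\geq0$ on $(0,1)$, define a measure $\mu_p$ on $[p,1)$ by
$$\mu_p=w(p)\delta_p\quad(n\text{ odd}),\qquad d\mu_p(s)=\frac{w(s)\,ds}{\sqrt{s^2-p^2}}\quad(n\text{ even}).$$
Given also a Lipschitz function $a\geq0$ on $[0,1]$ with $a(0)=a(1)=0$, set
\begin{equation}\label{defL}
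L=\det H\int F_s\,d\mu_p(s)-\frac{a'(p)}{p^m}\det H-m\,a(p)\kappa^{m-1}.
\end{equation}

\begin{lemma}\label{modelmin}
Among regular functions, the model minimizes $\int L$.
\end{lemma}

\begin{proof}
Let $(\nu,e_1,\dots,e_m)$ be a local oriented orthonormal frame with coframe $(\theta_0,\dots,\theta_m)$. Put $\omega_i=\langle D\nu,e_i\rangle$ and $\Phi=\omega_1\wedge\dots\wedge\omega_m$. The structure equations $d\omega_i=\sum_j\omega_{ij}\wedge\omega_j+\theta_0\wedge\theta_i$ give
$$d\Phi=\es_{m-1}(H_\perp/p)\,d\vol,\qquad dp\wedge\Phi=p^{-m}\det H\,d\vol.$$
By Stokes' formula for $a(p)\Phi$, the last two terms of \eqref{defL} have total integral
$$\int a(p)\big(\es_{m-1}(H_\perp/p)-m\kappa^{m-1}\big).$$
This is nonnegative by Maclaurin's inequality, and zero for the model. It remains to treat the first term.

Suppose $n$ is odd. Apply Proposition \ref{GB} with $d=m$ to $\Sigma=\{p=s\}$, on which $\langle\nu,dz\rangle=d\psi/s$ and $D\nu=H/s$. Here $A$ is the compression of $sH^{-1}$ to $\nu^\perp$, so $\det A\geq s^m/\det H_\perp=\kappa^{-m}$. Lemma \ref{algebra}(1) gives $\int_\Sigma F_s\,\Phi\geq\vol(\Sph^m)$, with equality for the model. Multiply by $w(s)s^m$ and integrate in $s$.

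Suppose $n$ is even. Embed $\HH^n$ as a hyperplane in $\HH^{n+1}$, with unit normal $\mathbf n$. Apply Proposition \ref{GB} with $d=n$ to
$$\Sigma=\{(z,c)\in\HH^n\times\R:\ p(z)^2/s^2+c^2=1\}$$
and the unit field $\nu'=\nabla\psi/s+c\,\mathbf n$. Again $\langle\nu',dz\rangle=d\psi/s$, and $D\nu'=(H/s)\oplus1$ is injective on $T\Sigma$. The matrix $A$ is the compression of $sH^{-1}\oplus0$ to $\nu'^\perp$. Where $p<s$, it has the eigenvalues of $sBH^{-1}B$, with $B=(\Id-\frac{p^2}{s^2}\nu\otimes\nu)^{1/2}$. For the latter matrix, Lemma \ref{algebra}(2) applies with $r_0=(s^2-p^2)/(s\lambda)$ and $\bar r=s/(p\kappa)$. So $P_+(A)\leq F_s$. On each of the two sheets of $\Sigma$ we have $|\det D\nu'|=\det H/(s^n|c|)$. Hence
$$\int_{\{p<s\}}\frac{F_s\det H}{\sqrt{s^2-p^2}}\geq\frac12s^m\vol(\Sph^n),$$
with equality for the model. Multiply by $w(s)$ and integrate in $s$.
\end{proof}

We now choose the weights so that the model also maximizes $L$ pointwise, for a given determinant.

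\begin{proposition}\label{calib}
For each $r\in(0,\frac12]$, the functions $w$ and $a$ can be chosen so that:
\begin{enumerate}
\item $L\leq(ne-m\coth r)\,e^{-n}\det H$ whenever $0<\det H\leq e^n$;
\item $L\leq C\det H$ for all $H>0$, where $C=C(n,r)$;
\item $\int L\geq\gamma(r)S(r)$ for every regular function.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: an inequality in one variable.} Put
$$\alpha=\frac{s^2}{e^2}<\frac13,\quad\beta=\frac{s^2-p^2}{e^2},\quad\iota=\frac2{m-1},\quad G(\zeta)=(1-\alpha\zeta^{-\iota})_+^\ell.$$
If $\det H=e^n$ and $\zeta=(p\kappa/e)^{m-1}$, then $F_s=G(\zeta)(1-\beta\zeta)_+$. Let $c_s=G'(1)(1-\beta)-\beta G(1)$. On the support of $\mu_p$, for both parities of $n$,
$$c_s=\ell\iota\,\frac{p^2}{e^2}(1-\alpha)^{\ell-1}\geq0.$$
We claim that $G(\zeta)(1-\beta\zeta)_+-c_s\zeta$ is maximal at $\zeta=1$.

Where $G>0$, its second derivative has the sign of $(\ell-1)\iota\alpha/(\zeta^\iota-\alpha)-\iota-1$. As $(\ell-1)\iota\leq1$, the function $G$ is convex up to some point of $(0,1)$ and concave afterwards. Its tangent line $T$ at $\zeta=1$ satisfies $T(0)=G(1)\big(1-\frac{\ell\iota\alpha}{1-\alpha}\big)\geq0$. Hence $G\leq T$ on $(0,\infty)$. The concave polynomial $T(\zeta)(1-\beta\zeta)-c_s\zeta$ is maximal at $1$, and its maximum is at least $T(0)\geq0$. This proves the claim, both for $\beta\zeta\leq1$ and for $\beta\zeta>1$.

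\emph{Step 2: the weights.} We choose $w\geq0$ so that
\begin{equation}\label{abel}
e^n\int G'(1)(1-\beta)\,d\mu_p=m(\coth r-e)\qquad(0<p<1).
\end{equation}
For $n$ odd, this formula defines $w$, and $w(p)=O(p^{-2})$. For $n$ even, put $X=1-p^2$, $Y=1-s^2$ and $B(Y)=sw(s)/2$. Then \eqref{abel} becomes the Abel equation
$$\int_0^X\frac{K(X,Y)B(Y)}{\sqrt{X-Y}}\,dY=m(\coth r-e),\qquad K=(e^2-s^2)^{\ell-1}(e^2-s^2+p^2).$$
The kernel $K$ is smooth and positive for $0\leq Y\leq X\leq1$. The right side is $X$ times a smooth positive function of $X$. Such an equation has a solution $B=\sqrt Y B_1$ with $B_1$ smooth on $[0,1]$ and $B_1(0)>0$; see \cite{At}. Divide by the right side to write the equation as $\int_0^X\tilde K(X,Y)B(Y)\,dY=1$. Since $p$ and $e$ decrease with $X$, we have $\partial_X\tilde K<0$. At a first positive zero of $B$, differentiation would give $\int_0^X\partial_X\tilde K\cdot B\,dY=0$, which is impossible. So $w\geq0$.

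Define $a$ by
$$m\,a(p)(e/p)^{m-1}=e^n\int c_s\,d\mu_p.$$
The integral $\int\alpha\,d\mu_p$ is bounded and tends to $0$ as $p\to1$, by \eqref{abel}. So $a\geq0$ is smooth on $(0,1)$ and vanishes at both ends. By Step 1, on $\{\det H=e^n\}$ the function $L$ is maximal at $\kappa=e/p$.

\emph{Step 3: the value at the model.} Near the model values we have $L=\lambda\Pi(p,\kappa)-Z(p,\kappa)$. The pair $(\Pi,Z)$ is the sum of $(-a'\kappa^m,\ ma\kappa^{m-1})$ and of
$$\big(w(p)p^m(\kappa^2-1)^{m/2},\ 0\big)\qquad(n\text{ odd}),$$
$$\int_p^1(p^2\kappa^2-s^2)^\ell\Big(\frac{p\kappa}{\sqrt{s^2-p^2}},\ \sqrt{s^2-p^2}\Big)w(s)\,ds\qquad(n\text{ even}).$$
Direct differentiation shows that each of these pairs satisfies
$$(1-\kappa^2)\Pi_\kappa+m\kappa\Pi+Z_p=0.$$
Along the curve $\kappa=e/p$ we have $d\kappa/dp=(1-\kappa^2)/e$. The maximality found in Step 2 gives $Z_\kappa=e(\Pi_\kappa-m\Pi/\kappa)$ there. So the total derivative of $Z$ along this curve is $-m\Pi/\kappa$. On the other hand, \eqref{abel} says that $Z=m(\coth r-e)$ on the curve, and this has derivative $-m/\kappa$. Thus $\Pi=1$ and $L=ne-m\coth r$ at the model.

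This proves (1) when $\det H=e^n$. The general case follows because, for fixed $p$ and $\kappa$, the ratio $L/\lambda$ is nondecreasing in $\lambda$.

The identity $\Pi=1$ reads $-a'/p^m=e^{-m}-\int(1-\alpha)^\ell\,d\mu_p$. It shows that $a'$ is bounded and that $L\leq(e^{-m}+\ell\int\alpha\,d\mu_p)\det H$, which gives (2).

Finally, $ne$ is the Laplacian of the model. So for the model, $\int L=S(r)-m\coth r\,V(r)=\gamma(r)S(r)$, and (3) follows from Lemma \ref{modelmin}.
\end{proof}

\section{Proof of Theorem \ref{main3}}\label{secpot}

Let $\theta:\HH^n\to[0,1]$ be continuous and nonzero, with support in the interior of a closed ball $B$. Let $\varphi$ be a positive continuous function on $[0,1]$.

\begin{definition}\label{defsol}
A \emph{solution} of $\det\Hess\psi=\theta\varphi(p)^n$ is a convex $1$-Lipschitz function $\psi$ such that:
\begin{enumerate}
\item $\det\Hess\phi\geq\theta\varphi(|\nabla\phi|)^n$ where a smooth $\phi$ touches $\psi$ from above;
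\item the reverse inequality holds where $\phi$ touches $\psi$ from below, provided that $|\nabla\phi|<1$ and $\Hess\phi>0$ there;
\item $\psi(y)=\min_{z\in B}\big(\psi(z)+\dist(y,z)\big)$ for all $y$.
\end{enumerate}
\end{definition}

For a convex $1$-Lipschitz function we have $0<p<1$ almost everywhere on $\{\det\Hess\psi>0\}$. So a solution satisfies the equation almost everywhere.

\begin{lemma}\label{exist}
Let $(\varphi_c)_{c\in\R}$ be a continuous family of such functions. Suppose it tends uniformly to $0$ as $c\to-\infty$, and to $\infty$ as $c\to\infty$. Then $\det\Hess\psi=\theta\varphi_c(p)^n$ has a solution for some $c$.
\end{lemma}

\begin{proof}
We use Perron's method with a vanishing discount. For $\eps\in(0,1)$, consider the convex $1$-Lipschitz functions $\psi$ which satisfy (1) with $\varphi=\varphi_{\eps\psi(y)}$ at each point $y$. This class contains $\log\cosh\dist(o,\cdot)-C/\eps$, for some $C$ independent of $\eps$. For any member, $\int_B\D\psi$ is at most the area of $\partial B$. This bounds $\eps\psi$ from above on $B$, independently of $\eps$.

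The supremum $\psi_\eps$ of the class belongs to the class. It satisfies (2), since otherwise a local maximum with a perturbed test function would be a larger member. It satisfies (3), since the right side of (3) is a member which is at least $\psi_\eps$. Along a sequence $\eps\to0$, the functions $\psi_\eps-\psi_\eps(o)$ converge locally uniformly and $\eps\psi_\eps$ tends to a constant $c$. Conditions (1)--(3) pass to the limit.
\end{proof}

\begin{lemma}\label{weak}
Let $r\in(0,\frac12]$, and let $\psi$ be a solution with $\varphi\leq e=e_r$. Then
$$\int\theta\,\varphi(p)^n\,\frac{ne(p)-m\coth r}{e(p)^n}\geq\gamma(r)S(r)\geq\frac{\omega\sinh^mr}{\cosh^2r}.$$
\end{lemma}

\begin{proof}
The second inequality comes from Lemma \ref{profile}. Take $L$ and $C$ from Proposition \ref{calib}. Extend $L$ outside $\{0<p<1,\ H>0\}$ by $C\det H\cdot1_{\{p\leq1\}}$. The extension is upper semicontinuous and at most $C\det H$. By Proposition \ref{calib}(1), it suffices to show that $\int L(\psi)\geq\gamma(r)S(r)$.

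For $\delta\in(0,1)$ let $\psi_\delta(y)=\min_z\big(\psi(z)+\dist(y,z)^2/2\delta\big)$. This function is convex, $1$-Lipschitz and $C^{1,1}$, and the minimizer $z(y)$ is $1$-Lipschitz in $y$. Let $B'$ be the $1$-neighborhood of $B$. Outside $B'$, the gradient of $\psi_\delta$ is a unit vector pointing away from $B$. Mollify $\psi_\delta+\dist(\cdot,B')^2$ and add a small multiple of $\cosh\dist(o,\cdot)$. This gives regular functions whose sets $\{p\leq1\}$ stay in a compact set, on which the $2$-jets converge boundedly almost everywhere. Proposition \ref{calib}(3) and Fatou's lemma yield
\begin{equation}\label{moreau}
\int_{B'}L(\psi_\delta)\geq\gamma(r)S(r).
\end{equation}

As $\delta\to0$, the $2$-jet of $\psi_\delta$ converges in measure on $B'$ to that of $\psi$. Indeed, by Lusin's theorem there is a compact set $Q\subset B'$ of almost full measure on which the $2$-jet of $\psi$ exists and is continuous. Each $z\in Q$ is the minimizer for $y=\exp_z(\delta\nabla\psi(z))$. The $2$-jet of $\psi_\delta$ at $y$ can be computed from the Taylor polynomial of $\psi$ at $z$, and is uniformly close to it. These points $y$ fill a volume at least $\vol(Q)$, since $z(y)$ is $1$-Lipschitz.

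It remains to exclude concentration of $\det H_\delta$, where $H_\delta=\Hess\psi_\delta$. Consider a point $y$ of twice differentiability with $p<1$. Let $T$ be the transvection taking $y$ to $z(y)$. Its length is at most $\delta$. The function $\dist(y',Ty')^2/2\delta$ has zero gradient at $y'=y$, and its Hessian there is at most $\delta\Id$. Moreover $\psi_\delta(y')-\dist(y',Ty')^2/2\delta$ touches $\psi\circ T$ from below at $y$. So if $H_\delta>\delta\Id$, Definition \ref{defsol}(2) gives $\det(H_\delta-\delta\Id)\leq\max\varphi^n$. In all cases, almost everywhere,
$$\det H_\delta\leq\max\varphi^n+\delta\,\es_{n-1}(H_\delta).$$
In a chart, the $\psi_\delta$ become uniformly Lipschitz convex functions after adding a fixed quadratic form. Hence $\int_{B'}\det(\Id+H_\delta)$ is bounded, and the last term above tends to $0$ in $L^1$. So Fatou's lemma lets us pass to the limit in \eqref{moreau}.
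\end{proof}

The following proposition contains Theorem \ref{main3}.

\begin{proposition}\label{potentials}
Let $E\subset\HH^n$ be compact, with volume $v$ and $\sigma=\sigma(v)$, and let $\eps>0$. There are smooth convex $1$-Lipschitz functions $\psi^\sharp$ and $\psi^\flat$ with the following properties.
\begin{enumerate}
\item[$(\sharp)$] If $v\leq V(2/5)$, then $\int_E\D\psi^\sharp>I(v)-\eps$, and $\D\psi^\sharp>n/(1.13\,\sigma+\eps)$ on $E$.
\item[$(\flat)$] If $v>0$, then $\D\psi^\flat>\frac n\sigma\big(1+\frac1{11}\min(\sigma,\frac12)^2\big)$ on $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\theta$ equal to $1$ near $E$, with $v'=\int\theta$ close to $v$. Put $\sigma'=\sigma(v')$.

$(\sharp)$ Apply Lemma \ref{exist} to the functions $\varphi=c\,e_r$, where $(c,r)$ runs along the curve $\big((0,1]\times\{\frac12\}\big)\cup\big(\{1\}\times(0,\frac12]\big)$. For the resulting solution, Lemma \ref{weak} gives
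$$\int\theta\,n\varphi(p)\geq c\,mv'\coth r+c^{-m}\gamma(r)S(r).$$
If $c<1$, then $r=\frac12$ and $v'\leq\omega\sinh^nr/\cosh^3r$, so $v'\coth r\leq\gamma(r)S(r)$. As $c^{-m}-1\geq m(1-c)$, the right side is at least its value at $c=1$. That value is $S(r)+I'(V(r))(v'-V(r))$, which is at least $I(v')$ by concavity.

Thus $\int\theta\,n\varphi(p)\geq I(v')$. Since $\max\varphi\leq\cosh\frac12\cdot\min\varphi$ and $\cosh\frac12<1.13$, it follows from \eqref{sigma} that $n\varphi>n/(1.13\,\sigma')$. It also follows that $\int_En\varphi(p)\geq I(v')\big(1-1.13\,(v'-v)/v'\big)$. Near $E$ we have $\D\psi=n\varphi(p)$ almost everywhere. Take $v'$ close enough to $v$ and mollify. (For $v=0$ the integral bound is trivial.)

$(\flat)$ Apply Lemma \ref{exist} to the constant functions $\varphi=c>0$. Put $r=0.9\min(\sigma',\frac12)$. We claim that $c\sigma'\geq\cosh^{1/4}r$. If $c\geq1/\sinh r$, this holds because $\sinh r\cosh^{1/4}r\leq r/0.9$. Otherwise $c\leq e_r$. Then Lemma \ref{weak} and the inequality $(ne-m\coth r)/e^n\leq\tanh^mr$ give
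$$(c\sigma')^n\geq\cosh^{n-3}r\geq\cosh^{n/4}r.$$
Since $\cosh^{1/4}(0.9s)>1+s^2/11$ for $0<s\leq\frac12$, we conclude as before.
\end{proof}

\section{Construction of sets with small boundary}\label{secsets}

Let $X\to(M,g)$ be a regular Riemannian covering, possibly disconnected, with deck group $\Gamma$. Fix $R\leq\frac1{50}$ and suppose that every $R$-ball of $X$ has volume at most $V(R)$. For $t\leq R$ we have $\tau\leq t^2\leq\frac1{2500}$ and $\frac{0.99}n\leq\gamma\leq\frac14$.

Given $\eps>0$, let $\chi(s)=\min(1,\max(0,s/\eps))$. We define a $\Gamma$-invariant function $q(y,t)$, for $0<t\leq R$, by the system
$$k_t(x,y)=\chi\big(q(x,t)+q(y,t)-\dist(x,y)\big),\qquad u(y,t)=\frac1{V(t)}\int_Xk_t(x,y)\,dx,$$
\begin{equation}\label{ode}
2\,\partial_tq=A:=1+2\gamma(t)(u-1),\qquad q(\cdot,R)=R/2.
\end{equation}
This is a locally Lipschitz differential equation in $C^0(M)$. Since $A\geq\frac12$, we have $q\leq R/2$ and hence
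\begin{equation}\label{ubound}
0\leq V(t)u\leq V(R).
\end{equation}
So the solution exists on $(0,R]$.

Each $q(\cdot,t)$ is $1$-Lipschitz. Indeed, if $q(y,t)-q(y',t)>\dist(y,y')$, then $u(y,t)\geq u(y',t)$. The inequality would therefore persist up to $t=R$, where it is false.

Put $b=\sqrt A$ and, for $\rho\in[0,22]$,
$$K_t(\rho)=1+\tau(\rho-1)-\tau^2(\rho-1)^2.$$
We need two elementary inequalities.

\begin{lemma}\label{elem}
For $\rho\in[0,22]$ we have
\begin{equation}\label{xside}
b\big[(1-\tau)u^{-1/n}+\tau\rho\big]\geq K_t(\rho)\qquad(u>0),
\end{equation}
\begin{equation}\label{yside}
(K_t(\rho)-1)u+\frac{\gamma(u-1)^2}{4A}\geq\frac\tau n(\rho-\rho^{-m})\qquad(u\geq0,\ \rho>0).
\end{equation}
\end{lemma}

\begin{proof}
Write $\delta=\rho-1$ and $s=1+\tau\delta$. Put $\alpha=2\gamma\leq\frac12$ and $\beta=\alpha/s$. By the weighted arithmetic-geometric inequality, the bracket in \eqref{xside} is at least $su^{-\beta/2}$, and
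$$A=1-\alpha+\alpha u\geq u^\beta\Big(\frac\alpha\beta\Big)^\beta\Big(\frac{1-\alpha}{1-\beta}\Big)^{1-\beta}\geq u^\beta\exp\Big(-\frac{(\beta-\alpha)^2}{\alpha(1-\alpha)}\Big).$$
The last step uses $\log x\leq x-1$. The final fraction is at most $\tau^2\delta^2/s^2$. So the left side of \eqref{xside} is at least $s-\tau^2\delta^2/(2s)\geq K_t(\rho)$.

For \eqref{yside}, put $j=K_t(\rho)-1=\tau\delta(1-\tau\delta)$, and note that $\tau|\delta|\leq\frac1{100}$. Suppose first that $n\delta\geq5$. If $u\geq\frac12$, then $ju\geq0.49\,\tau\delta\geq\tau\rho/n$. If $u\leq\frac12$, the second term is at least $\gamma/16\geq\tau\rho/n$.

Suppose now that $n\delta\leq5$. The second term is at least $\min\big(\gamma(u-1)^2/8,\ |u-1|/16\big)$. So the left side is at least $j-2j^2/\gamma\geq\tau\delta-4n\tau^2\delta^2$. We have $\rho^{-m}\geq \exp(-m\delta)$, and $x-1+\exp(-x)\geq x^2/7$ for $x\leq5$. Therefore
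$$\delta-\frac{\rho-\rho^{-m}}n=\frac{m\delta-1+\rho^{-m}}n\geq\frac{m^2\delta^2}{7n}\geq4n\tau\delta^2,$$
which completes the proof.
\end{proof}

For $t_0\in(0,R)$ define a measure on $X\times[t_0,R]$, and the density of boundary at a point $y$, by
$$d\mu(x,t)=\frac{b(x,t)}{S(t)}\,dx\,dt,\qquad c(y)=\int|\nabla_yk_t(x,y)|\,d\mu(x,t).$$

\begin{proposition}\label{sets}
For every $\eta>0$ there is $t_0\in(0,R/2)$ with the following property. For all $\eps\leq\eta$, almost every $y$ and all $\rho\in[0,22]$,
$$\rho^m\Big(\int_{t_0}^RK_t(\rho)\,u(y,t)\,dt-c(y)\Big)\geq T(\rho^n-1)-3\cdot22^m\eta,$$
where $T=\frac1n\int_{t_0}^R\tau\,dt$.
\end{proposition}

\begin{proof}
Let $v_0>0$ be a lower bound for the volumes of $\frac\eta2$-balls in $X$. Choose $t_0<\min(\eta,R/2)$ such that $v_0\int_{t_0}^R\gamma/V\,dt>R$. Suppose that $q(y,t_0)>\eta$. Then $k_t(\cdot,y)=1$ on $B(y,\eta/2)$ for all $t\geq t_0$, so $\int_{t_0}^R\gamma u\,dt>R$. This contradicts $\gamma u\leq\partial_tq$. Thus $q(y,t_0)\leq\eta$, and
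\begin{equation}\label{mean}
\int_{t_0}^R2\gamma(u-1)\,dt=t_0-2q(y,t_0)\geq-2\eta.
\end{equation}

Regard $A$ as a function of $(u,t)$, and let
$$G(u,t)=\frac{u-1}2+\frac{\log A}{4\gamma}.$$
Then $G(1,t)=0$ and $G_u=\frac12(1+1/A)\in(0,\frac32]$. As $\gamma$ decreases, $G_{ut}$ has the sign of $u-1$, so $G_t\geq0$.

Fix $x$, and put $z=|\nabla q(y,t)-\nabla_y\dist(x,y)|$. Since $|\nabla_y\dist|\leq1$, we have $z^2-z\leq\langle\nabla q,\nabla q-\nabla_y\dist\rangle$. By the Cauchy--Schwarz inequality,
$$b(x)z-(z^2-z)\leq\frac{(1+b(x))^2}4\leq\frac12\Big(1+\frac1{A(y)}\Big)\frac{A(x)+A(y)}2.$$
Multiplying by $\chi'$, we get for almost every $(x,y,t)$
$$b(x,t)|\nabla_yk_t|\leq G_u(u(y,t),t)\,\partial_tk_t+\langle\nabla q,\nabla_yk_t\rangle.$$
Integrate in $x$, divide by $S$ and integrate in $t$. Since $\gamma\nabla u=\partial_t\nabla q$ by \eqref{ode},
$$c(y)\leq\int_{t_0}^R\Big(G_u\,\Big(u+\frac{\partial_tu}h\Big)+\frac{\partial_t|\nabla q|^2}{2\gamma h}\Big)dt.$$
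The last term has nonpositive integral, because $1/(\gamma h)$ increases and $\nabla q=0$ at $t=R$. This is the reason for the form of \eqref{ode}.

Integrate the term $G_u\,\partial_tu/h$ by parts. We have $(1/h)'=\gamma$ and $G_t\geq0$. At $t=R$ we have $G\leq0$ by \eqref{ubound}, and at $t=t_0$ we have $-G/h\leq t_0$. Hence
$$c(y)\leq\eta+\int_{t_0}^R(uG_u-\gamma G)\,dt.$$
From $\log A\geq1-1/A$ we get $G\geq u-1-\gamma(u-1)^2/A$. Moreover $uG_u=u-\gamma(u-1)-\gamma(1-2\gamma)(u-1)^2/A$. With \eqref{mean} and $1-3\gamma\geq\frac14$, this gives
$$c(y)\leq3\eta+\int_{t_0}^R\Big(u-\frac{\gamma(u-1)^2}{4A}\Big)dt.$$
The proposition now follows from \eqref{yside}; the case $\rho=0$ is trivial.
\end{proof}

\section{Proofs of Theorem \ref{main1} and Theorem \ref{main2}}\label{secproof}

\begin{proof}[Proof of Theorem \ref{main2}]
Write $N=\HH^n/\Gamma$. Pull back the covering $\HH^n\to N$ by a smooth map of nonzero degree. We get a $\Gamma$-covering $X\to M$ and an equivariant smooth map $f_0:X\to\HH^n$.

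Suppose that $V_{(\Mtil,\gtil)}(R)\leq V(R)$ for some $R\leq\frac1{50}$. Then Section \ref{secsets} applies to $X$. Fix a small $\eta>0$ and take $t_0$ from Proposition \ref{sets}. Note that $T\geq T_0:=\frac1n\int_{R/2}^R\tau\,dt>0$. Then take a small $\eps\leq t_0/4$. Below, $C$ denotes constants which may depend on $\eta$ but not on $\eps$.

\medskip
\emph{Step 1: barycenter maps.} Let $\psi_{x,t}$ be a measurable equivariant family of smooth convex $1$-Lipschitz functions on $\HH^n$. Its \emph{barycenter map} sends $y\in X$ to the minimum point of
\begin{equation}\label{bary}
z\longmapsto\int k_t(x,y)\psi_{x,t}(z)\,d\mu(x,t)+\frac\eps2\dist(z,f_0(y))^2.
\end{equation}
This function is $\eps$-strongly convex, and its gradient is Lipschitz in $y$. So the barycenter map is equivariant and Lipschitz. Its Lipschitz constant and its distance from $f_0$ are bounded independently of the family.

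Write equivariant maps as $\exp_{f_0}\xi$, and bound the sup norm and Lipschitz constant of $\xi$. In this way we obtain a set $\K$ of equivariant maps, compact and convex in the space of continuous sections $\xi$, which contains all barycenter maps.

\medskip
\emph{Step 2: images of the sets.} Triangulate $M$ by simplices of diameter less than $\eps$. Take them so small that, for each $f\in\K$, the image of each lifted simplex injects into $N$. Order the $n$-simplices of $M$.

Let $f\in\K$. It descends to a map $M\to N$ of nonzero degree. To each point of $N$ outside the image of the $(n-1)$-skeleton, assign the first simplex on which the local degree over that point is nonzero. Lifting, we get an equivariant family of disjoint sets $E_Q\subset f(Q)$, indexed by the $n$-simplices $Q$ of $X$. They cover $\HH^n\setminus Z$, where $Z$ is the image of the $(n-1)$-skeleton of $X$, a closed null set. Their boundaries lie in $Z$. Under a uniformly small change of $f$, they change only in a small neighborhood of $Z$.

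For a finite union $\Omega$ of $n$-simplices, let $E_\Omega=\bigcup_{Q\subset\Omega}E_Q$. Its volume $v$ is continuous in $f$. Put $\sigma=\sigma(v)$. Apply Proposition \ref{potentials} to the union of $\overline{E}_\Omega$ with the points of $Z$ within distance $1$ of $f(\Omega)$, a compact set of the same volume. The resulting inequalities hold on $E_\Omega$ for all nearby maps. They are preserved by convex combinations, as $\D$ is concave.

A finite partition of unity on $\K$ therefore gives functions $\psi^\sharp_\Omega$ and $\psi^\flat_\Omega$ which depend continuously on $f$. They satisfy the inequalities $(\sharp)$ on $E_\Omega$ whenever $\sigma\leq\frac3{10}$, and $(\flat)$ whenever $\sigma\geq t_0$. Since $\Gamma$ is torsion free, it acts freely on the nonempty sets $\Omega$, and we make these choices equivariantly.

Let $\Omega_{x,t}$ be the union of the $n$-simplices on which $k_t(x,\cdot)\equiv1$. By the symmetry of $k_t$ and \eqref{ubound},
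\begin{equation}\label{volomega}
\vol(\Omega_{x,t})\leq u(x,t)V(t)\leq V(R).
\end{equation}
A point $y$ lies in $\Omega_{x,t}$ as soon as $q(x,t)+q(y,t)-\dist(x,y)\geq3\eps$. This quantity increases in $t$ at speed at least $\frac12$. Hence the function $U(y,t)=V(t)^{-1}\vol\{x:y\in\Omega_{x,t}\}$ satisfies
\begin{equation}\label{U}
\int_{t_0}^R|u-U|\,dt\leq C\eps.
\end{equation}

\medskip
\emph{Step 3: a fixed point.} Given $(x,t)$ and $f\in\K$, abbreviate $\Omega=\Omega_{x,t}$, and let $v$ and $\sigma$ be as above. Put
$$\sigma_x=u(x,t)^{1/n}\sigma_t,\qquad\bar\sigma=\max(\sigma_x,\sigma_t)\leq\sinh\tfrac1{50}.$$
Let $\psi_{x,t}=\psi^\sharp_\Omega$ if $\sigma\leq12\bar\sigma$ and $\psi_{x,t}=\psi^\flat_\Omega$ if $\sigma\geq13\bar\sigma$, and interpolate linearly in $\sigma$ in between. If $\Omega$ is empty, let $\psi_{x,t}=0$. The barycenter map of this family depends continuously on $f$. By Schauder's theorem it equals $f$ for some $f\in\K$. We fix this $f$.

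The gradient of \eqref{bary} vanishes at $z=f(y)$. Differentiating in $y$ gives, almost everywhere,
$$\mathbf H\circ df=-\int\nabla\psi_{x,t}\otimes d_yk_t\,d\mu+\eps\,d(\exp_z^{-1})\circ df_0,$$
where $\mathbf H\geq\int k_t\Hess\psi_{x,t}\,d\mu$ is the Hessian of \eqref{bary}. The map $\exp_z^{-1}$ is $1$-Lipschitz. So the sum of the singular values of the right side is at most $c(y)+C\eps$. By the arithmetic-geometric inequality and the concavity of $\det^{1/n}$,
\begin{equation}\label{jac}
|\Jac f(y)|^{1/n}\int1_{\Omega_{x,t}}(y)\,\D\psi_{x,t}(f(y))\,d\mu(x,t)\leq c(y)+C\eps.
\end{equation}

Define a bounded invariant function $\rho\leq|\Jac f|^{1/n}$ as follows. For $y$ in a simplex $Q$, put
$$\rho(y)^n=\frac{|\Jac f(y)|}{\#\big(Q\cap f^{-1}(f(y))\big)}\quad\text{if }f(y)\in E_Q,$$
and $\rho(y)=0$ otherwise. By the area formula, $f$ pushes the measure $\rho^n\,dy$ on $\Omega$ to the hyperbolic volume on $E_\Omega$. In particular
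\begin{equation}\label{mass}
v=\int_\Omega\rho^n,\qquad\int_M\rho^n=\vol(N).
\end{equation}

\medskip
\emph{Step 4: $\rho\leq22$ almost everywhere.} Suppose that the essential supremum $\Lambda$ of $\rho$ exceeds $22$. Choose a generic point $y$ with $\rho(y)\geq22$ and $(1+t_0^2)\rho(y)\geq\Lambda$. Let $(x,t)$ be such that $y\in\Omega=\Omega_{x,t}$. Then $f(y)\in E_\Omega$, and $\sigma\leq\Lambda\sigma_x$ by \eqref{volomega} and \eqref{mass}. Write $b=b(x,t)$. Inequality \eqref{xside} with $\rho=0$ gives $b/\sigma_x\geq(1-\tau)/\sigma_t$. Since $b^2\geq\frac12$, we also have $b/\bar\sigma\geq0.7/\sigma_t$. Recall that $\tau\leq\sigma_t^2$ and $t_0\leq\sigma_t$.

If $\sigma\leq13\bar\sigma$, then $(\sharp)$ gives at $f(y)$
$$\rho(y)\,b\,\D\psi_\Omega^\sharp\geq\frac{22\,nb}{15\,\bar\sigma}\geq1.02\,\frac n{\sigma_t}.$$
If $\sigma\geq12\bar\sigma$, then $(\flat)$ gives
$$\rho(y)\,b\,\D\psi_\Omega^\flat\geq\frac n{\sigma_t}\cdot\frac{1-\sigma_t^2}{1+\sigma_t^2}\,(1+13\sigma_t^2).$$
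Both bounds are at least $\frac n{\sigma_t}(1+2\sigma_t^2)$, which is at least $(1+\tau)h$ by \eqref{sigma}. By concavity, $\rho(y)\,b\,\D\psi_{x,t}\geq(1+\tau)h\geq K_t(2)h$. Now \eqref{jac} and \eqref{U} give
$$\int_{t_0}^RK_t(2)\,u(y,t)\,dt-c(y)\leq C\eps.$$
This contradicts Proposition \ref{sets} with $\rho=2$, provided that $3\cdot22^m\eta<T_0$ and $\eps$ is small.

\medskip
\emph{Step 5: integration.} We now know that $\sigma\leq22\sigma_x<\frac12$ for all $(x,t)$. We claim that
\begin{equation}\label{gain}
\int_{E_\Omega}\D\psi_{x,t}\geq I_t(v)-\eps.
\end{equation}
For $\psi^\sharp_\Omega$ and $\sigma\leq13\bar\sigma$, this follows from $(\sharp)$ and Lemma \ref{profile}. For $\psi^\flat_\Omega$ and $\sigma\geq12\bar\sigma$, it follows from $(\flat)$, because
$$\frac{I_t(v)}v\leq\frac n\sigma\cosh\sigma_t\,(1+\sigma_t\sigma)\leq\frac n\sigma\cosh\frac\sigma{12}\,\Big(1+\frac{\sigma^2}{12}\Big)\leq\frac n\sigma\Big(1+\frac{\sigma^2}{11}\Big).$$
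The claim follows by concavity.

H\"older's inequality, \eqref{volomega} and \eqref{mass} give $(u(x,t)V(t))^{1/n}v^{m/n}\geq\int_\Omega\rho^m$. Together with \eqref{xside}, this yields
\begin{equation}\label{holder}
b(x,t)\,I_t(v)\geq h(t)\int_\Omega\rho^mK_t(\rho).
\end{equation}

Multiply \eqref{jac} by $\rho^m$ and integrate over $M$. All functions of $(x,y)$ involved are $\Gamma$-invariant. So we may let either variable range over $M$, while the other ranges over $X$. Using \eqref{gain}, \eqref{holder} and \eqref{U}, we obtain
\begin{align*}
\int_M\rho^mc&\geq\int_{t_0}^R\int_M\frac{b(x,t)}{S(t)}\Big(\int_{E_{\Omega_{x,t}}}\D\psi_{x,t}\Big)dx\,dt-C\eps\\
&\geq\int_{t_0}^R\int_M\frac1{V(t)}\Big(\int_{\Omega_{x,t}}\rho^mK_t(\rho)\Big)dx\,dt-C\eps\\
&\geq\int_M\rho^m\int_{t_0}^RK_t(\rho)\,u\,dt\,dy-C\eps.
\end{align*}
By Proposition \ref{sets} and \eqref{mass},
$$T_0\big(\vol(N)-\vol(M,g)\big)\leq3\cdot22^m\eta\,\vol(M,g)+C\eps.$$
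The left side is positive and independent of $\eta$ and $\eps$. Letting $\eps\to0$ and then $\eta\to0$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Passing to the orientation cover changes neither the universal cover nor the ratio of the two volumes. So we may assume that $M$ is oriented. Apply Theorem \ref{main2} to the identity map $(M,g)\to(M,hyp)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABP} \emph{The ABP method in hyperbolic space and the sharp Euclidean Michael--Simon inequality}, preprint, arXiv:2612.46903.

\bibitem{Al} H. Alpert, \emph{Growth in the universal cover under large simplicial volume}, arXiv:2402.04932.

\bibitem{At} K. E. Atkinson, \emph{An existence theorem for Abel integral equations}, SIAM J. Math. Anal. 5 (1974), 729--736.

\bibitem{BK} F. Balacheff and S. Karam, \emph{Macroscopic Schoen conjecture for manifolds with non-zero simplicial volume}, arXiv:1709.10049.

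\bibitem{BT} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. 37 (1976), 1--44.

\bibitem{Be} R. Berman, \emph{Bergman kernels and equilibrium measures for line bundles over projective manifolds}, Amer. J. Math. 131 (2009), 1485--1524.

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem{Ca} X. Cabr\'e, \emph{Isoperimetric, Sobolev, and eigenvalue inequalities via the Alexandroff--Bakelman--Pucci method: a survey}, arXiv:1507.04563.

\bibitem{CV} O. Chodosh and N. Vikman, \emph{Macroscopic scalar curvature bounds on surfaces}, arXiv:2609.00186.

\bibitem{EGM} J. M. Espinar, J. A. G\'alvez and P. Mira, \emph{Hypersurfaces in $\HH^{n+1}$ and conformally invariant equations: the generalized Christoffel and Nirenberg problems}, J. Eur. Math. Soc. 11 (2009), 903--939.

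\bibitem{Gu} L. Guth, \emph{Volumes of balls in large Riemannian manifolds}, Ann. of Math. 173 (2011), 51--76.

\bibitem{Ka} S. Karam, \emph{Growth of balls in the universal cover of surfaces and graphs}, arXiv:1304.3567.

\bibitem{KS} S. Karam and S. Sabourau, \emph{Macroscopic scalar curvature bounds on graphs}, arXiv:2611.03277.

\bibitem{Kt} A. Katok, \emph{Entropy and closed geodesics}, Ergodic Theory Dynam. Systems 2 (1982), 339--365.

\bibitem{OA} OpenAI, \emph{An integral scalar curvature bound for real simplicial volume}, preprint (2026), github.com/openai/math.

\bibitem{Sa} S. Sabourau, \emph{Macroscopic scalar curvature and local collapsing}, arXiv:2006.00663.

\bibitem{Sc} R. Schoen, \emph{Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, Lecture Notes in Math. 1365, Springer, 1989, 120--154.

\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

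\bibitem{Vi} J. Viaclovsky, \emph{Conformal geometry, contact geometry, and the calculus of variations}, Duke Math. J. 101 (2000), 283--316.

\bibitem{WZ} Y. Wei and X. Zhang, \emph{Alexandrov--Fenchel inequalities for convex bodies in hyperbolic space}, arXiv:2611.41083.

\bibitem{Zh} H. Zhang, \emph{Uniform comparison of hyperbolic ball volumes on the universal cover}, arXiv:2607.10424.

\end{thebibliography}

\end{document}
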